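\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\lambda}
\newcommand{\vk}{\varkappa}
\newcommand{\pa}{\partial}
\newcommand{\ti}{\tilde}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}

\numberwithin{equation}{section}

\begin{document}
\title[Mixing of white noise under the KdV flow]{Mixing of white noise under the KdV flow\\ via the Marchenko equation}
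\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Korteweg--de Vries (KdV) flow on the line is mixing with respect to
white noise. In fact, it has the Kolmogorov property. The proof adds one soliton to a
white noise solution by means of the Marchenko equation and determines its long-time
asymptotics. This also gives an explicit formula for the velocity of the soliton.
\end{abstract}

\maketitle

\section{Introduction and main results}

Gaussian white noise is an invariant measure for the Korteweg--de Vries equation
\begin{equation}\label{kdv}
q_t-6qq_x+q_{xxx}=0 .
\end{equation}
On the circle this is due to Quastel and Valk\'o \cite{QV}. There the flow is not
ergodic, since the periodic eigenvalues are conserved, and every solution is almost
periodic in time \cite{KT}. On the line, the flow was constructed by Killip, Murphy and
Visan \cite{KMV}. Now conserved quantities can be carried off to infinity, so that a
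return to equilibrium becomes possible. Whether the flow on the line is mixing, or even
ergodic, was left open in \cite{KMV} and to our knowledge has remained open. In this
paper we show that it is.

Our approach has some resemblance to the work of Egorova, Michor and Teschl \cite{EMT} on KdV shock
waves. Instead of analyzing a Riemann--Hilbert problem, they solve the finite rank part of
the Marchenko equation explicitly and merely estimate the rest in the region of
interest. This asks very little of the initial data. We consider data
which have no scattering matrix at all. We solve a rank one Marchenko equation over a
background which is itself white noise, and we estimate its effect away from the ray on
which the soliton travels. Behind the soliton this effect is exponentially small. We thus
obtain pairs of solutions which approach each other locally, and these play the role of
the stable manifolds in Hopf's argument.

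Let $\PP$ be the law of $q=Q'$, where $Q$ is a two-sided standard Brownian motion, and let
$S_aq=q(\cdot+a)$. Write $g(x,z)$ for the diagonal of the Green's function of
$-\pa_x^2+q$ on the line. We first recall how the flow is defined. The approximating
flows go back to \cite{KV}.

\begin{proposition*}[\cite{KMV}]
Let $\vk=k\E^{\I\pi/8}$ with $k$ large. The equation
\begin{equation}\label{hk}
q_t=\re\,\pa_x\big(16\vk^5g(x,-\vk^2)+4\vk^2q\big)
\end{equation}
is globally well-posed in $H^{-1}(\R/2L\Z)$ and preserves periodic white noise. Let
$T^{k,L}_tq$ be its solution whose initial value is the periodic extension of
$q|_{[-L,L]}$. Then the KdV flow
\[
T_tq=\lim_{k\to\infty}\lim_{L\to\infty}T_t^{k,L}q
\]
exists as a limit in probability in $H^{-1}_{loc}$. The maps $T_t$ preserve $\PP$, they
form a group up to null sets, and $t\mapsto T_tq$ is almost surely continuous in
$H^{-1}_{loc}$.
\end{proposition*}

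Nothing else about $T_t$ will be assumed. It does not matter for us along which sequences
the limits are taken, nor which value in $(0,\pi/2)$ is chosen for $\arg\vk$. Our main
result is as follows.

\begin{theorem}\label{main}
For all $a\in\R$ and $\tau\neq0$, the map $S_aT_\tau$ is a Kolmogorov automorphism with
respect to $\PP$. In particular, it has countable Lebesgue spectrum on the orthogonal
complement of the constants, and the KdV flow is ergodic and mixing of all orders: for
bounded measurable $F_1,\dots,F_n$,
\begin{equation}\label{mix}
\EE\prod_{j=1}^nF_j(T_{t_j}q)\to\prod_{j=1}^n\EE F_j
\qquad\text{as }\ \min_{i\ne j}|t_i-t_j|\to\infty .
\end{equation}
\end{theorem}

Approximating a density by bounded functions in \eqref{mix}, we get the return to
equilibrium.

\begin{corollary}
If the law of the initial condition is absolutely continuous with respect to $\PP$, then
the law of the solution at time $t$ converges to $\PP$ on every measurable set as
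$t\to\pm\infty$. This applies to white noise plus an arbitrary real function in
$L^2(\R)$.
\end{corollary}

The soliton asymptotics behind Theorem~\ref{main} is our second result. For fixed
$\la\in\R$, the equation $-u''+qu=\la u$ almost surely has a real solution which is square
integrable near $-\infty$ (Lemma~\ref{real}). Put $W(x)=\int_{-\infty}^xu^2$ and normalize
$u$ by $W(0)=1$. For $c>0$, the Marchenko equation
\[
K(x,x')+F(x,x')+\int_{-\infty}^xK(x,s)F(s,x')ds=0,\qquad F(x,x')=c^{-1}u(x)u(x'),
\]
has the solution $K(x,x')=-u(x)u(x')/(c+W(x))$. The new potential
\begin{equation}\label{dress}
\ti q=q+2\frac{d}{dx}K(x,x)=q-2\pa_x^2\log(c+W)
\end{equation}
has the eigenvalue $\la$, with eigenfunction $\ti u=u/(c+W)$. Set
\begin{equation}\label{gamma}
\gamma(\la)=\frac{\int_0^\infty s^{1/2}\E^{-2\la s-s^3/6}ds}
{2\int_0^\infty s^{-1/2}\E^{-2\la s-s^3/6}ds},
\qquad v(\la)=-4\la-\frac1{\gamma(\la)} .
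\end{equation}
Here $\gamma$ is the Lyapunov exponent of white noise (cf.\ \cite{Hal,DG}).

\begin{theorem}\label{soliton}
Let $q$ be white noise, and let $(\la,c)\in\R\times(0,\infty)$ be independent of $q$ with
an absolutely continuous distribution.
\begin{enumerate}
\item[(i)] The law of $\ti q$ is absolutely continuous with respect to $\PP$. In
particular, $T_t\ti q$ is defined.
\item[(ii)] For every $t$ there is a solution $u_t$ of $-u''+(T_tq)u=\la u$, which does not
depend on $c$, such that almost surely
\[
T_t\ti q=T_tq-2\pa_x^2\log(c+W_t),\qquad W_t(x)=\int_{-\infty}^xu_t^2 .
\]
\item[(iii)] For all $s\in\R$ and $\tau>0$, almost surely
\[
\frac1t\log W_t(st)\to2\gamma(\la)\big(s-v(\la)\big)
\qquad\text{as } t\to\infty,\ t\in\tau\N .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The normalized eigenfunction of $T_t\ti q$ has mass $W_t(x)/(c+W_t(x))$ to the left of
$x$. By (iii) it therefore travels with velocity $v(\la)$. As $\la=-\kappa^2\to-\infty$ we
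have $v\sim4\kappa^2$, the velocity of a free soliton. As $\la\to+\infty$ we have
$\gamma\sim1/(8\la)$ and $v\sim-12\la$, the group velocity of linear waves with wave
number $2\sqrt\la$.
\end{remark}

The classical precedent for Theorem~\ref{main} is the infinite gas of hard rods
\cite{Sin,AGL}, whose dynamics is explicit. Effective velocities in a dense KdV soliton
gas were predicted by El \cite{El}. The closest rigorous results we know concern the Toda
lattice: Aggarwal \cite{A} determined the effective velocities in thermal equilibrium,
and Aggarwal and Nicoletti obtained the fluctuations and the hydrodynamic limit
\cite{AN1,AN2}. We do not use these works. We obtain no rate in \eqref{mix}, and we do not
decide whether the flow is Bernoulli.

Several of our tools are borrowed. Formula \eqref{dress} is the double commutation method
\cite{GT}. Entire matrices acting on Weyl functions are used to describe integrable flows
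by Kotani \cite{Kot} and Remling \cite{Rem}, and Lemma~\ref{rigid} is modeled on
Bennewitz's proof of the Borg--Marchenko theorem \cite{Ben}. The proof of
Theorem~\ref{soliton}\,(i) ends with Carmona's averaging over boundary conditions
\cite{Car}; related descriptions of white noise eigenfunctions are found in \cite{DL}. The
passage from stable manifolds to the Kolmogorov property is the Hopf--Sinai argument.

\section{Spectral theory for the Schr\"odinger operator with white noise potential}

All potentials below are of the form $q=Q'$ with $Q$ real and continuous. A solution of
\begin{equation}\label{sch}
-\psi''+q\psi=z\psi
\end{equation}
is a $C^1$ function such that $(\psi'-Q\psi)'=-Q\psi'-z\psi$. For $y=\im z>0$ we write
\[
\kappa=\sqrt{-z}=\kappa_1-\I\kappa_2,\quad \kappa_1,\kappa_2>0,\qquad
\omega(z)=1+|z|+y^{-1},
\]
and we let $\Sigma_\delta=\{z:|z|\ge1,\ y\ge\delta|z|\}$. The lower half-plane is reached
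by conjugation. The constants $C$, $B$ may change from line to line, and $\|\cdot\|_p$ is
the norm of $L^p(\PP)$. Put
\[
\Lambda(x)=1+\max_{|s-x|\le1}|Q(s)-Q(x)| .
\]

\begin{lemma}\label{local}
For $z\in\C$, and for $I=[x-1,x]$ or $I=[x,x+1]$, every solution of \eqref{sch} satisfies
\[
|\psi(x)|^2+|\psi'(x)|^2\le C(\Lambda(x)+|z|)^3\int_I|\psi|^2 .
\]
\end{lemma}

\begin{proof}
Let $Q(x)=0$, $K=\Lambda(x)+|z|$, $a=\psi(x)$ and $b=\psi'(x)/K$. The vector
$(\psi,(\psi'-Q\psi)/K)$ solves a linear system whose matrix has first row $(Q,K)$ and norm
$O(K)$. Hence
\[
\psi(x+s/K)=a+bs+O(\delta|a|+\delta^2|b|),\qquad |s|\le\delta\le1 .
\]
The mean of $|a+bs|^2$ over $[0,\delta]$ or $[-\delta,0]$ is at least
$C^{-1}(|a|^2+\delta^2|b|^2)$. For a small absolute constant $\delta$ this dominates the
error, and so $\int_I|\psi|^2\ge C^{-1}K^{-1}(|a|^2+|b|^2)$.
\end{proof}

Call $q$ \emph{admissible} if $\Lambda(x)\le C\log^B(2+|x|)$ for some $C,B$. Periodic
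potentials are admissible, and so is almost every sample of white noise. Applying
Lemma~\ref{local} at the integers to two solutions with Wronskian one, we see that
admissible potentials are limit point at $\pm\infty$. Let $\psi_\pm$ be the Weyl
solutions, square integrable near $\pm\infty$, and set
\[
m_\pm(x,z)=\frac{\psi_\pm'}{\psi_\pm},\qquad
\mu_\pm=\pm\im m_\pm=\frac{y}{|\psi_\pm(x)|^2}\Big|\int_x^{\pm\infty}|\psi_\pm|^2\Big|,
\qquad n_\pm=m_\pm\pm\kappa .
\]
Then
\begin{equation}\label{ric}
m_\pm'+m_\pm^2=q-z,\qquad \mu_-'=y-2\mu_-\re m_-,\qquad g=\frac1{m_--m_+},
\end{equation}
and Lemma~\ref{local} gives
\begin{equation}\label{mod}
\max\big(|m_\pm|,\mu_\pm^{-1},|g|\big)\le
\max_\pm\frac{1+|m_\pm|^2}{\mu_\pm}\le\frac{C(\Lambda(x)+|z|)^3}{y}.
\end{equation}
The same bound holds for the problem on an interval containing $[x-1,x+1]$, with any
separated self-adjoint boundary conditions. For white noise, periodic or not, all
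$L^p(\PP)$ norms of these quantities are thus $O(\omega^B)$.

We need three standard facts. First, the Weyl functions are continuous under locally
uniform convergence of $Q$, because the Weyl discs shrink to a point. Second,
$m_\pm/\kappa\to\mp1$ as $z\to\I\infty$, which follows from the first fact by scaling.
Third, the measure in the Herglotz representation of $\pm m_\pm(0,\cdot)$ determines $q$ on
the corresponding open half-line. This is the Borg--Marchenko theorem; see \cite{EGNT} for
distributional potentials.

For the rest of this section $q$ is white noise.

\begin{lemma}\label{moments}
For $p<\infty$ and $z\in\Sigma_\delta$,
\begin{equation}\label{mom}
\|n_\pm\|_p\le C_{p,\delta}|\kappa|^{-1/2},\qquad \|g\|_p\le C_{p,\delta}|\kappa|^{-1}.
\end{equation}
Moreover, for all $z$ with $y>0$,
\begin{equation}\label{mean}
\EE\big(m_-^3-m_+^3+3z(m_--m_+)\big)=1+4z\,\EE m_- .
\end{equation}
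\end{lemma}

\begin{proof}
By reflection, $m_+$ has the law of $-m_-$, so we consider $m_-$ and drop the index. The
process $m$ is stationary and adapted, it has all moments, and $dm=dQ-(z+m^2)dx$. It\^o's
formula for $m^2$ gives $\EE m^3=\frac12-z\EE m$, which is \eqref{mean}. For $D=|n|^2/\mu$
it gives
\[
dD=\frac{2\re n}{\mu}\,dQ+\Big(\frac1\mu-2\kappa_1D-\frac{yD}{\mu}\Big)dx .
\]
Since $(\re n)^2/\mu^2\le D/\mu$, stationarity of $D^p$ implies
$2\kappa_1\EE D^p\le(2p-1)\EE(D^{p-1}/\mu)$ for $p\in\N$. From
$(\mu-\kappa_2)^2\le|n|^2=D\mu$ and $\mu\le\kappa_2+|n|$ we get
\[
\mu^{-1}\le(D+2\kappa_2)\kappa_2^{-2},\qquad |n|\le D+\sqrt{\kappa_2D}.
\]
In $\Sigma_\delta$ both $\kappa_1$ and $\kappa_2$ are comparable to $|\kappa|$. So for
large $|z|$ we have $\EE D^p\le C|\kappa|^{-2}\EE D^{p-1}$, and hence
$\|D\|_p\le C|\kappa|^{-2}$. As $|g|\le1/\mu$, this proves \eqref{mom} for large $|z|$. For
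bounded $|z|$ use \eqref{mod}.
\end{proof}

We turn to real energies. Define
\begin{equation}\label{xi}
\Xi(m,w)=2w\big(\la+m^2+mw+\tfrac13w^2\big)=2V(m+w)-2V(m),
\end{equation}
where $V(m)=\la m+m^3/3$.

\begin{lemma}\label{real}
Fix $\la\in\R$. Almost surely \eqref{sch} with $z=\la$ has a nonzero real solution $u$,
unique up to a factor, such that $W(x)=\int_{-\infty}^xu^2<\infty$. The pair
\[
m=u'/u,\qquad w=u^2/W
\]
is stationary. Its value at $x$ depends only on $q|_{(-\infty,x]}$ and has the density
$Z_\la^{-1}\E^{-\Xi(-m,w)}$ on $\R\times(0,\infty)$, where $Z_\la$ is the normalizing
constant. In particular, $\EE w=2\gamma(\la)$. For $z=\la+\I y$ and $y\downarrow0$,
\begin{equation}\label{bdry}
m_-(0,z)=m(0)+\frac{\la-z}{w(0)}+o(y)\quad\text{a.s.},\qquad
\re\big(z\,\EE m_-\big)\to\la\gamma(\la).
\end{equation}
\end{lemma}

\begin{proof}
Consider the Langevin equation
\begin{equation}\label{lang}
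dX=P\,dx,\qquad dP=X\,dQ-\big(\la X+\tfrac14X^5+2X^2P\big)dx .
\end{equation}
Its generator is the Hamiltonian vector field of
$H=\frac12P^2+\frac\la2X^2+\frac1{24}X^6$ plus $X^2(\frac12\pa_P^2-2P\pa_P)$. It maps $H$
to a function bounded above by $X^2/2$, so there is no explosion. The measure
$\E^{-4H}dX\,dP$ is infinitesimally invariant, hence invariant \cite[Thm.~4.9.17]{EK}.
Take a two-sided stationary solution, on a larger probability space, and put
\[
W=\exp\int_0^xX^2,\qquad u=X\sqrt W .
\]
Then $W'=u^2$ and $u'=(P+\frac12X^3)\sqrt W$, and \eqref{lang} becomes
$du'=u\,dQ-\la u\,dx$. The ergodic theorem gives $W(-\infty)=0$ and $W(+\infty)=\infty$.
By the limit point property $u$ is unique up to a factor, so $(m,w)(x)$ is a function of
$q|_{(-\infty,x]}$. The substitution $w=X^2$, $m=P/X+X^2/2$ has constant Jacobian and turns
$4H$ into $\Xi(-m,w)$. Integrating out $m$ shows that $w$ has a density proportional to
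$w^{-1/2}\E^{-2\la w-w^3/6}$.

The operator on $(-\infty,0)$ with boundary condition $\psi'(0)=m(0)\psi(0)$ has the
eigenfunction $u$. Its Green's function at the endpoint, $(m_-(0,z)-m(0))^{-1}$, is
therefore the Borel transform of a measure with mass $w(0)$ at $\la$. This is the first
claim in \eqref{bdry}. By \eqref{ric} and stationarity of $\log\mu_-$,
\[
\re(z\,\EE m_-)=\tfrac\la2\,\EE(y/\mu_-)+\EE(y\mu_-).
\]
Here $y/\mu_-\to w$ and $y\mu_-\to0$, and both are dominated by \eqref{mod}.
\end{proof}

By \eqref{bdry}, $m$ and $w$ are jointly measurable in $(q,\la)$. The next lemma says that
the phase shift $q\mapsto q-2w'$ caused by a tall soliton is close to a translation by
$2/\kappa$.

\begin{lemma}\label{tall}
Let $\la=-\kappa^2$, $\kappa\to+\infty$, and $\eta=w-2\kappa$. Then
$\|\eta\|_p=O(\kappa^{-1/2})$ for $p<\infty$. For every $f\in C_c^\infty(\R)$ we have
$\kappa\langle\eta,f\rangle\to\langle q,f\rangle$ in $L^2(\PP)$.
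\end{lemma}

\begin{proof}
The density of $\eta$ on $(-2\kappa,\infty)$ is proportional to
$(2\kappa+\eta)^{-1/2}\E^{-\kappa\eta^2-\eta^3/6}$, and the exponent is at most
$-\frac23\kappa\eta^2$. This gives the first claim. By \eqref{lang},
$\frac12w''=P^2+qw+\kappa^2w-\frac14w^3-ww'$, that is,
\[
\kappa\eta-q=-\eta'-\tfrac34\eta^2+
\frac1{2\kappa}\Big(q\eta+P^2-\tfrac12\eta''-\tfrac12(\eta^2)'-\tfrac14\eta^3\Big).
\]
Test with $f$ and move the derivatives onto $f$. The term $\int f\eta\,dQ$ is an It\^o
integral, and $P$ is Gaussian with variance $1/4$. So every term on the right tends to
zero in $L^2(\PP)$.
\end{proof}

\section{The Cauchy problem for the KdV equation with white noise initial data}

In this section we characterize $T_tq$ by its Weyl functions. Let $p,p'$ be admissible
potentials. We say that a matrix function $\M(z)$, with $\det\M=1$ and
$\M(\bar z)=\overline{\M(z)}$, \emph{connects} $p$ to $p'$ with \emph{multipliers}
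$a_\pm(z)$ if
\begin{equation}\label{conn}
\M(z)\begin{pmatrix}1\\ m_\pm(p;0,z)\end{pmatrix}
=a_\pm(z)\begin{pmatrix}1\\ m_\pm(p';0,z)\end{pmatrix},\qquad y>0 .
\end{equation}
Under composition the multipliers are multiplied.

A random function $h(z)\ge0$ on the upper half-plane is called \emph{tame} if there are
events $\Omega_j$, increasing to a set of full measure, such that each function
$\EE(1_{\Omega_j}h(z))$ is $O(\omega^B)$ for some $B$ and is bounded on every
$\Sigma_\delta$. Sums of tame functions are tame, and so are their products with finite
random variables. If $h$ is a tame function of white noise, and $p$ is a random potential
whose law has a density $\rho$ with respect to $\PP$, then $h(p)$ is tame: restrict to the
events $\rho(p)\le j$. By \eqref{mod} and \eqref{mom}, the functions $|n_\pm|$,
$|m_\pm/\kappa|$ and $|\kappa g|$ are tame.

\subsection{Uniqueness}
The first part of the following lemma is Domar's argument \cite{Dom}.

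\begin{lemma}\label{liou}
{\rm(a)} If $U\ge0$ is continuous and subharmonic near the disc $|z-z_0|\le1$, then
\[
\sup_{|z-z_0|\le1/2}U\le C_B\int_{|z-z_0|\le1}U(z)\,|\im z|^B\,dA(z).
\]
{\rm(b)} If $f$ is a random real entire function and $\log^+|f|$ is tame, then $f$ is
almost surely constant.
\end{lemma}

\begin{proof}
(a) Let $A$ be the integral and $d(z)=1-|z-z_0|$. Let $Ud^{B+2}$ attain its maximum $S$ at
$z_1$, and put $r=d(z_1)/2$. On the disc of radius $r$ about $z_1$ we have
$U\le Sr^{-B-2}$, and the strip $|\im z|<\delta r$ covers at most a fraction $2\delta$ of
this disc. Hence
\[
S(2r)^{-B-2}=U(z_1)\le2\delta Sr^{-B-2}+\delta^{-B}r^{-B-2}A .
\]
Choose $\delta=2^{-B-4}$.

(b) By (a), the function $U(z)=\EE(1_{\Omega_j}\log^+|f(z)|)$ is continuous, subharmonic and
of polynomial growth. It is bounded on $\Sigma_\delta$ and on its mirror image. The
Phragm\'en--Lindel\"of principle in the two remaining sectors shows that $U$ is bounded.
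The means of $\log^+|f|$ over the circles $|z|=r$ increase with $r$, so they are almost
surely bounded on $\Omega_j$. Thus $f$ is bounded.
\end{proof}

\begin{lemma}\label{rigid}
Let $p,p'$ be admissible random potentials, and let the law of $p$ be absolutely
continuous with respect to $\PP$. If an entire matrix $\M$ connects $p$ to $p'$ and
$\log^+|a_\pm|$ are tame, then $p=p'$ and $\M=\pm\id$ almost surely.
\end{lemma}

\begin{proof}
The first row of \eqref{conn} gives $\M_{12}=g(p)(a_--a_+)$ and
$\M_{11}=a_--\M_{12}m_-(p)$. Hence Lemma~\ref{liou}\,(b) applies to $z\M_{12}^2$ and to
$\M_{11}$. So $\M_{12}=0$, $\M_{11}$ is a real constant $b$, and
\[
m_\pm(p')=b^{-2}m_\pm(p)+b^{-1}\M_{21}.
\]
Subtracting these two equations and letting $z\to\I\infty$ gives $b^2=1$. Since $\M_{21}$
is real entire, the Herglotz measures of $p$ and $p'$ agree. Thus $p=p'$ on both open
half-lines, and on $\R$ because the primitives are continuous. Then $\M_{21}=0$.
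\end{proof}

\subsection{Time evolution of the Weyl solutions}

\begin{lemma}\label{evol}
For every $t$ and almost every $q$ there is an entire matrix $M_t(z)=M_t(q;z)$ which
connects $q$ to $T_tq$, with multipliers $\alpha_\pm$, such that
\begin{enumerate}
\item[(a)] $\big|\log|\alpha_\pm|\mp4t\re\kappa^3\big|$ is tame;
\item[(b)] $\EE\log|\alpha_-|=t\re(1+4z\,\EE m_-)$;
\item[(c)] $\EE\sup_{|z|\le R}\log\|M_t(z)\|<\infty$ for all $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The approximating flows.} The equation $\psi_t=A\psi'-\frac12A'\psi$ is compatible
with \eqref{sch} if and only if $q_t=-\frac12A'''+2(q-z)A'+q'A$. Since
$g'''=4(q-z)g'+2q'g$, for \eqref{hk} we can take
\[
A=\tfrac12(A_\vk+A_{\bar\vk}),\qquad
A_\vk=\frac{\vk^2}{z+\vk^2}(4z+2q_\vk),\qquad q_\vk=2\vk^2-4\vk^3g(\cdot,-\vk^2).
\]
Consider first a smooth periodic solution $q(s)$. At each $x$ we obtain a traceless linear
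system in time for $(\psi,\psi')$. Its coefficients are bounded in $x$, so it takes Weyl
solutions to Weyl solutions. They are also analytic in $|z|<k^2$. The fundamental matrix
at $x=0$ is therefore analytic in this disc and connects $q(0)$ to $q(t)$.

The product $\psi_+\psi_-$ is a constant multiple of $g$, and
$\Theta=\frac12\log(\psi_-/\psi_+)$ satisfies $\Theta_x=1/(2g)$ and $\Theta_t=A/(2g)$. Fix a
real $f\in C_c^\infty(-1,1)$ with $\int f=1$. Averaging $\Theta$ against $f$, we find for
the multipliers
\begin{equation}\label{mult}
\log|\alpha_\pm|=\mp\re\int_0^tJ^k(q(s))\,ds+h_\pm(q(t))-h_\pm(q(0)),
\end{equation}
where $J^k=\int fA/(2g)\,dx$ and
\[
h_\pm=\tfrac12\log|\kappa g(0,z)|\pm\tfrac12\re\int f(x)\int_0^x(n_--n_+)\,dx'\,dx .
\]
Up to a translation at constant speed, \eqref{hk} reads $Q_t=\re(16\vk^5g)$. For this
equation the coefficients of the linear system are polynomials in $g$ and $m_\pm$ at
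$-\vk^2$ and $-\bar\vk^2$. Approximating $Q$ uniformly by smooth functions, we see that
the above statements, including \eqref{mult}, hold for all periodic potentials with
continuous primitive.

\emph{Estimates at a fixed time.} The formal limit of $J^k$ is
$J=\langle(q+2z)/g,f\rangle$. Differentiating $m_--m_+$ twice by means of \eqref{ric} gives
\begin{align*}
\frac{q+2z}{g}&=-\tfrac12(m_--m_+)''+m_-^3-m_+^3+3z(m_--m_+)\\
&=-4\kappa^3-\tfrac12(n_--n_+)''+3\kappa(n_-^2+n_+^2)+n_-^3-n_+^3 .
\end{align*}
For white noise on the line, \eqref{mod} and Lemma~\ref{moments} now show that
\begin{equation}\label{stat}
\begin{gathered}
\EE J=1+4z\,\EE m_-,\\
\|J+4\kappa^3\|_2+\|h_\pm\|_2\ \text{ is $O(\omega^B)$ and is bounded on every }\Sigma_\delta .
\end{gathered}
\end{equation}
The $O(\omega^B)$ bound also holds for periodic white noise, uniformly in large $L$. As
$L\to\infty$, the Weyl functions of the periodic extension of $q|_{[-L,L]}$ converge to
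those of $q$ in every $L^p(\PP)$. We can therefore choose $L_k\to\infty$ with two
properties. The solutions $q^k(s)=T_s^{k,L_k}q$ satisfy $q^k(t)\to T_tq$ in probability.
And $q^k(0)$ obeys \eqref{mom} at $z=-\bar\vk^2$ with $p=8$ and constants independent of
$k$. By \eqref{ric},
\[
q_\vk-q=-\tfrac12(n_-+n_+)'-\tfrac12(n_-^2+n_+^2)-\vk g\,(n_--n_+)^2,
\]
with the right-hand side evaluated at $-\vk^2$. Pair this with $f/g(\cdot,z)$ and use
$(1/g)'=m_+^2-m_-^2$, \eqref{mod} and H\"older's inequality. The result is
\begin{equation}\label{jk}
\|J^k(q^k(0))-J(q^k(0))\|_2\le Ck^{-1/2}\omega^B,\qquad |z|\le k^2/2 .
\end{equation}

\emph{The limit.} Let $M^k$ be the matrix connecting $q^k(0)$ to $q^k(t)$, with
multipliers $\alpha^k_\pm$. Since $q^k(s)$ has the same law for all $s$, \eqref{mult} gives
\begin{align*}
\big\|\log|\alpha^k_\pm|\mp4t\re\kappa^3\big\|_2&\le|t|\,\|J^k+4\kappa^3\|_2+2\|h_\pm\|_2,\\
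\EE\log|\alpha_-^k|&=t\re\EE J^k,
\end{align*}
with the right-hand sides evaluated at $q^k(0)$. By \eqref{jk}, these converge for fixed
$z$ to the corresponding quantities in \eqref{stat}. Moreover, \eqref{conn} and \eqref{mod}
yield $\EE\log\|M^k(z)\|\le C\omega^B$ for $|z|\le k^2/2$. The function $\log\|M^k\|$ is
nonnegative and subharmonic. So by Lemma~\ref{liou}\,(a), (c) holds for $M^k$ uniformly in
large $k$.

Hence the laws of $(q^k(0),q^k(t),M^k)$ are tight for locally uniform convergence of
primitives and of analytic functions. A subsequence converges in law to a triple
$(q,T_tq,M_t)$ with $M_t$ entire. Relation \eqref{conn} passes to the limit. Properties
(a) and (c) follow from Fatou's lemma, and (b) from the uniform $L^2$ bound. Finally, two
copies of $M_t$ which are independent given $q$ agree up to sign by Lemma~\ref{rigid}. So
$M_t$ can be chosen as a function of $q$.
\end{proof}

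The transfer matrix $\mathcal T_a(q)$ of \eqref{sch} from $0$ to $a$ is entire and connects
$q$ to $S_aq$, with multipliers $\exp(\mp\kappa a+\int_0^an_\pm)$. Apply
Lemma~\ref{rigid} to the quotients of the two sides of the matrix identities below. The
exponential factors in the multipliers cancel, and we obtain almost surely
\begin{equation}\label{cov}
\begin{gathered}
T_tS_a=S_aT_t,\qquad M_t(S_aq)\mathcal T_a(q)=\pm\mathcal T_a(T_tq)M_t(q),\\
M_{s+t}(q)=\pm M_s(T_tq)M_t(q).
\end{gathered}
\end{equation}

\section{Proof of Theorem \ref{soliton}}

Below we fix $\la$ where convenient and then use Fubini's theorem. We write
\[
\ti w=\frac{u^2}{c+W},\qquad \ti m=\frac{\ti u'}{\ti u}=m-\ti w .
\]
Then $\ti q=q-2\ti w'$ and $\ti w'=2\ti m\ti w+\ti w^2$. Since
$0\le\ti w\le w\le C(\Lambda+|\la|)^3$ by Lemma~\ref{local}, the potential $\ti q$ is
admissible for every $c>0$.

\subsection{Absolute continuity}
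Let $\mathcal I$ be a compact interval. We show that
\begin{equation}\label{ac}
\int_{\mathcal I}\EE\int_0^\infty\ti u(0)^2F(\ti q)\,dc\,d\la
\le C_{\mathcal I}\,\EE\big(\Lambda(0)^3F\big)
\end{equation}
for all measurable $F\ge0$. This implies (i), because $\ti u(0)\neq0$ almost surely. By the
monotone class theorem we may assume that $F$ depends only on the potential on $[-R,R]$,
where $R\ge1$.

The inner integral does not depend on the normalization of $u$, so in this subsection we
take $W(-R)=1$. Denote values at $-R$ by the index $0$. The pair $(m_0,w_0)$ is independent
of $q|_{[-R,R]}$. We replace the variables $(m_0,w_0,c)$ by
\[
\ti m_0=m_0-\ti w_0,\qquad \ti w_0=\frac{w_0}{1+c},\qquad r=w_0-\ti w_0 ,
\]
which range over $\R\times(0,\infty)^2$. Let $\chi=\ti u/\ti u_0$. We have
$\ti u_0^2=\ti w_0^2/w_0$ and $dw_0\,dc=w_0\ti w_0^{-2}\,dr\,d\ti w_0$, so that
\begin{equation}\label{jac}
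\ti u(0)^2\,dm_0\,dw_0\,dc=\chi(0)^2\,d\ti m_0\,dr\,d\ti w_0 .
\end{equation}
The function $\chi$ solves \eqref{sch} with potential $\ti q$, $z=\la$, $\chi(-R)=1$ and
$\chi'(-R)=\ti m_0$. Moreover,
\begin{equation}\label{Y}
\ti m=\frac{\chi'}{\chi},\qquad \ti w=\frac{\chi^2}{Y},\qquad
Y(x)=\frac1{\ti w_0}-\int_{-R}^x\chi^2>0 .
\end{equation}
For fixed initial values we thus have $d\ti Q=dQ+b\,dx$, where the drift
$b=-2(2\ti m\ti w+\ti w^2)$ is a continuous adapted functional of $\ti Q$.

We apply Girsanov's theorem, stopping when $|b|$ or $1/Y$ becomes large and then removing
the stopping by monotone convergence. It shows that the law of $\ti q$ on $[-R,R]$ has the
density
\[
G=1_{\{Y(R)>0\}}\exp\Big(\int_{-R}^Rb\,dQ-\frac12\int_{-R}^Rb^2dx\Big)
\]
with respect to $\PP$. In this formula $\chi$, $Y$, $\ti m$, $\ti w$ and $b$ are computed
from the integration variable $q$ in place of $\ti q$, so that
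$d\ti m=dQ-(\la+\ti m^2)dx$. It\^o's formula and \eqref{xi} give
\[
d\,\Xi(\ti m,\ti w)=-b\,dQ+\tfrac12b^2dx+2\ti w\,dx .
\]
This remains valid across the zeros of $\chi$, since $\Xi(\ti m,\ti w)$ is a polynomial in
$\chi$, $\chi'$ and $1/Y$. As $\ti w=-(\log Y)'$, we obtain
\[
G=1_{\{Y(R)>0\}}\frac{Y(-R)^2}{Y(R)^2}
\exp\Big(\Xi(\ti m_0,\ti w_0)-\Xi\big(\ti m(R),\ti w(R)\big)\Big).
\]
By \eqref{xi} and since $V$ is odd,
$\Xi(-m_0,w_0)-\Xi(\ti m_0,\ti w_0)=\Xi(-\ti m_0,r)$. By \eqref{Y}, for fixed $q$ and
$\ti m_0$,
\[
\frac{Y(-R)^2}{Y(R)^2}\,d\ti w_0=\frac{d\ti w(R)}{\chi(R)^2},
\]
and $\ti w(R)$ ranges over $(0,\infty)$ when $Y(R)>0$. Put
$\Pi(m)=\int_0^\infty\E^{-\Xi(m,w)}dw$. Combining these identities with Lemma~\ref{real}
and \eqref{jac} gives
\[
\EE\int_0^\infty\ti u(0)^2F(\ti q)\,dc=\frac1{Z_\la}\,
\EE\Big(F(q)\int_\R\Pi(-\ti m_0)\,\frac{\chi(0)^2}{\chi(R)^2}\,
\Pi\Big(\frac{\chi'(R)}{\chi(R)}\Big)d\ti m_0\Big).
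\]
The form $m^2+mw+w^2/3$ is positive definite, so $\Pi(m)\le C/(1+m^2)$ for
$\la\in\mathcal I$. Also $Z_\la^{-1}$ is bounded on $\mathcal I$. It remains to show that
\begin{equation}\label{car}
\int_{\mathcal I}\frac{\chi(0)^2}{\chi(R)^2+\chi'(R)^2}\,d\la\le C\Lambda(0)^3
\end{equation}
for all $q$ and $\ti m_0$. The Pr\"ufer angle $\theta$ of $\chi$ at $R$ satisfies
$d\theta/d\la=\int_{-R}^R\chi^2/(\chi(R)^2+\chi'(R)^2)$. So the integral in \eqref{car}
equals
\[
\int_0^\pi\sum_{\la_j(\theta)\in\mathcal I}\varphi_j(0;\theta)^2\,d\theta .
\]
Here $\la_j(\theta)$ and $\varphi_j$ are the eigenvalues and normalized eigenfunctions on
$[-R,R]$, with the boundary condition $\ti m_0$ at $-R$ and the angle $\theta$ at $R$. The
sum is at most $C_{\mathcal I}\im g_\theta(0,\I)$, where $g_\theta$ is the diagonal Green's
function of that problem. Now \eqref{mod} gives \eqref{car}, and (i) is proved.

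\subsection{Time evolution of the soliton}
For vectors in $\C^2$ write $[\mathbf a,\bb]=a_1b_2-a_2b_1$. This form is invariant under
$M_t$. Put
\[
\bu=\begin{pmatrix}u(0)\\ u'(0)\end{pmatrix},\qquad \bu_t=M_t(\la)\bu,\qquad
\Psi(z)=u(0)\begin{pmatrix}1\\ m_-(0,z)\end{pmatrix}.
\]
For $z=\la+\I y$, \eqref{bdry} gives $\Psi(z)\to\bu$ and
$[\bu,\Psi(z)]=(\la-z)W(0)+o(y)$. The potential $T_tq$ also satisfies \eqref{bdry}, and
$M_t(z)\Psi(z)$ is the initial vector of its Weyl solution at $-\infty$. Therefore $\bu_t$
is the initial vector of a solution $u_t$ at energy $\la$ which is square integrable near
$-\infty$, and $[\bu_t,M_t(z)\Psi(z)]=(\la-z)W_t(0)+o(y)$. Expanding $M_t$ at $\la$ yields
the evolution of the norming constant,
\begin{equation}\label{norm}
W(0)-W_t(0)=[\bu_t,\pa_zM_t(\la)\bu].
\end{equation}

Next, let $\psi$ solve \eqref{sch} with $y>0$. Set $\Gamma=(u\psi'-u'\psi)/(\la-z)$, so
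that $\Gamma'=u\psi$. Direct differentiation shows that $\ti\psi=\psi-\ti u\,\Gamma$ solves
the equation with potential $\ti q$ (cf.\ \cite{GT}), and that
\[
\ti\psi'=\psi'-\frac{u'\Gamma}{c+W}-\ti w\ti\psi,\qquad
|\ti\psi|^2=|\psi|^2-\Big(\frac{|\Gamma|^2}{c+W}\Big)' .
\]
The second identity shows that $\ti\psi_+$ is square integrable near $+\infty$. For
$\psi=\psi_-$ the function $\Gamma$ is bounded near $-\infty$, so $\ti\psi_-$ is square
integrable there. By the first identity, the matrix
\[
\D_t(z)=\begin{pmatrix}1&0\\-\frac{u_t(0)^2}{c+W_t(0)}&1\end{pmatrix}
\Big(\id+\frac{N_t}{z-\la}\Big),\qquad N_t\bb=\frac{[\bu_t,\bb]}{c+W_t(0)}\,\bu_t,
\]
connects $T_tq$ to the admissible potential
\[
\hat q=T_tq-2\pa_x^2\log(c+W_t).
\]
In the same way, $\D_0$ connects $q$ to $\ti q$. Note that $N_t^2=0$.

We claim that $\D_tM_t\D_0^{-1}$ is entire. Indeed, the coefficient of $(z-\la)^{-2}$ in
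\[
\Big(\id+\frac{N_t}{z-\la}\Big)M_t(z)\Big(\id-\frac{N_0}{z-\la}\Big)
\]
is $-N_tM_t(\la)N_0=0$. The residue maps $\bb$ to
\[
[\bu,\bb]\Big(\frac1{c+W_t(0)}-\frac1{c+W(0)}
-\frac{[\bu_t,\pa_zM_t(\la)\bu]}{(c+W_t(0))(c+W(0))}\Big)\bu_t ,
\]
and this vanishes by \eqref{norm}.

By (i), Lemma~\ref{evol} provides $M_t(\ti q)$, and (a) of that lemma holds for its
multipliers. So the entire matrix
\[
\M=\D_t\,M_t(q)\,\D_0^{-1}\,M_t(\ti q)^{-1}
\]
connects $T_t\ti q$ to $\hat q$. The multipliers of $\D_t$ and $\D_0^{-1}$ are bounded by a
finite random variable times $1+(1+|m_\pm|)/y$. Here $m_\pm$ belongs to $T_tq$ and to
$\ti q$, respectively, so these multipliers are tame. By Lemma~\ref{evol}\,(a), the
function $\log^+|\alpha_\pm(q)/\alpha_\pm(\ti q)|$ is tame as well. Lemma~\ref{rigid} now
gives $T_t\ti q=\hat q$, which is (ii).

\subsection{The velocity}
For $z=\la+\I y$, the function $\log(|M_\tau(z)\Psi(z)|/|\Psi(z)|)$ has the same
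expectation as $\log|\alpha_-|$, because $T_\tau$ preserves $\PP$. Its modulus is at most
$\log\|M_\tau(z)\|$. Let $y\downarrow0$. Then Lemma~\ref{evol}\,(b), (c) and \eqref{bdry}
give
\[
\EE\log\frac{|\bu_\tau|}{|\bu|}=\tau(1+4\la\gamma)=-\tau\gamma v .
\]
The variables $\log(|\bu|^2/W(0))$ and $\log(|\bu_\tau|^2/W_\tau(0))$ have the same law. They
are integrable by Lemma~\ref{real}. Let $a=s\tau$ and $U=S_aT_\tau$. Since
$(\log W)'=w$ and $\EE w=2\gamma$, the variable $\ell=\log(W_\tau(a)/W(0))$ is integrable,
with
\[
\EE\ell=2\gamma\,(s-v)\,\tau .
\]
By \eqref{cov},
\[
\log\frac{W_{n\tau}(na)}{W(0)}=\sum_{j=0}^{n-1}\ell(U^jq).
\]
Birkhoff's theorem shows that this sum, divided by $n$, converges almost surely to a limit
with mean $\EE\ell$. We do not yet know that $U$ is ergodic. However, again by
\eqref{cov}, replacing $q$ by $S_bq$ changes the sum by
\[
\int_0^bw(x;U^nq)\,dx-\int_0^bw(x;q)\,dx ,
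\]
which is bounded in $L^1(\PP)$. So the limit is translation invariant, and hence constant.
This proves (iii).

\section{Proof of Theorem \ref{main}}

We first show that a quantity which is unchanged by adding tall solitons is constant.

\begin{lemma}\label{triv}
Let $G\in L^\infty(\PP)$ and $\la_0\in\R$. If $G(\ti q)=G(q)$ for almost every $(q,\la,c)$
with $\la<\la_0$, then $G$ is constant.
\end{lemma}

\begin{proof}
Let $F(q)=\Phi(\langle q,f_1\rangle,\dots,\langle q,f_n\rangle)$, with
$\Phi\in C_c^\infty(\R^n)$ and $f_j\in C_c^\infty(\R)$. Such functions span a dense
subspace of $L^2(\PP)$. Take $\la$ uniformly distributed on
$\mathcal I=[-K^2-1,-K^2]$, with $K$ large, and $c$ uniformly distributed on $[1,2]$. Let
$\rho$ be the density of the law of $\ti q$. For $b\in\R$ put
\[
\ti q^{\,b}=q-2\pa_x^2\log\big(cW(b)+W\big).
\]
This potential is obtained by applying $S_b$, then \eqref{dress}, then $S_{-b}$. So its law
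has the density $\rho\circ S_b$. By assumption $G(\ti q^{\,b})=G(q)$ almost surely, and
therefore
\[
\EE\big((\rho\circ S_b)\,FG\big)=\EE\big(F(\ti q^{\,b})\,G(q)\big).
\]
Let $b\to-\infty$. The left side tends to $\EE(FG)$, since translations are mixing and
$\rho\in L^1(\PP)$. On the right side $W(b)\to0$, so that $\ti q^{\,b}\to q-2w'$. Thus
\[
\int_{\mathcal I}\EE\Big(\big(F(q-2w')-F(q)\big)G(q)\Big)d\la=0 .
\]
We have $\langle q-2w',f_j\rangle=\langle q,f_j\rangle+2\langle\eta,f_j'\rangle$. Multiply
by $K$ and let $K\to\infty$. Taylor's formula and Lemma~\ref{tall} give
\[
\EE\Big(G\sum_j\pa_j\Phi\,\langle q,f_j'\rangle\Big)=0 .
\]
Applied to the translates of $F$, this says that $\EE(G\cdot F\circ S_b)$ has zero
derivative in $b$. Letting $b\to\infty$, we get $\EE(FG)=\EE F\,\EE G$.
\end{proof}

The inverse of a Kolmogorov automorphism is again one, so let $\tau>0$ and $U=S_aT_\tau$.
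By Lemma~\ref{tall}, $\gamma(\la)\to\infty$ as $\la\to-\infty$. Hence there is $\la_0$ such
that $v(\la)>a/\tau$ for $\la<\la_0$. For such $\la$, Theorem~\ref{soliton}\,(iii) shows
that $W_{n\tau}(na)$ almost surely tends to zero exponentially in $n$. The same is true of
$W_{n\tau}(na+R)$ for each $R>0$. Indeed, the logarithm of the ratio is
$\int_0^Rw(x;U^nq)dx$, which is stationary and integrable, hence $o(n)$. For $f$ smooth and
supported in $[-R,R]$, Theorem~\ref{soliton}\,(ii) gives
\[
|\langle U^n\ti q-U^nq,f\rangle|\le\frac2c\,W_{n\tau}(na+R)\int|f''| .
\]
In particular, for almost every $(q,\la,c)$ with $\la<\la_0$, the left side is less than
$n^{-2}$ for all large $n$.

Let $\mathcal A$ be the partition generated by finitely many events
$\{\langle q,f_j\rangle>r_j\}$ with $0\ne f_j\in C_c^\infty(\R)$. The variables
$\langle U^nq,f_j\rangle$ are Gaussian with a fixed variance. By the Borel--Cantelli lemma,
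they almost surely lie within $n^{-2}$ of $r_j$ only finitely often. Consequently $U^nq$
and $U^n\ti q$ belong to the same atom of $\mathcal A$ for all large $n$.

Now let $G$ be the indicator of an event in the tail $\sigma$-algebra
$\bigcap_N\bigvee_{n\ge N}U^{-n}\mathcal A$. For each $N$, outside a null set, $G(q)$ is a
function of the atoms containing $U^nq$, $n\ge N$. By Theorem~\ref{soliton}\,(i), $\ti q$
almost surely avoids these null sets. Hence $G(\ti q)=G(q)$, and $G$ is constant by
Lemma~\ref{triv}. So the factor of $U$ generated by $\mathcal A$ is a Kolmogorov
automorphism.

An increasing sequence of such partitions generates the full $\sigma$-algebra. A factor of
zero entropy is independent of every Kolmogorov factor, and so it must be trivial. By the
Rokhlin--Sinai theorem, $U$ is a Kolmogorov automorphism. It therefore has countable
Lebesgue spectrum and is mixing of all orders. For these facts see \cite[Ch.~18]{Gl} and
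\cite{CFS}.

Taking $U=T_1$ gives \eqref{mix} for integer times. By continuity of the orbits, each set
$\{F_j\circ T_s:0\le s\le1\}$ is compact in $L^2(\PP)$. This extends \eqref{mix} to real
times and completes the proof of Theorem~\ref{main}.

\begin{thebibliography}{99}
\bibitem{A} A. Aggarwal, \emph{Effective velocities in the Toda lattice}, arXiv:2503.11407.
\bibitem{AN1} A. Aggarwal and M. Nicoletti, \emph{Fluctuations for the Toda lattice}, arXiv:2604.14346.
\bibitem{AN2} A. Aggarwal and M. Nicoletti, \emph{Hydrodynamic limit of the Toda lattice}, arXiv:2611.23805.
\bibitem{AGL} M. Aizenman, S. Goldstein, and J. L. Lebowitz, \emph{Ergodic properties of an infinite one dimensional hard rod system}, Comm. Math. Phys. \textbf{39} (1975), 289--301.
\bibitem{Ben} C. Bennewitz, \emph{A proof of the local Borg--Marchenko theorem}, Comm. Math. Phys. \textbf{218} (2001), 131--132.
\bibitem{Car} R. Carmona, \emph{One-dimensional Schr\"odinger operators with random or deterministic potentials: new spectral types}, J. Funct. Anal. \textbf{51} (1983), 229--258.
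\bibitem{CFS} I. P. Cornfeld, S. V. Fomin, and Ya. G. Sinai, \emph{Ergodic Theory}, Springer, New York, 1982.
\bibitem{DG} B. Derrida and E. Gardner, \emph{Lyapounov exponent of the one dimensional Anderson model: weak disorder expansions}, J. Physique \textbf{45} (1984), 1283--1295.
\bibitem{Dom} Y. Domar, \emph{On the existence of a largest subharmonic minorant of a given function}, Ark. Mat. \textbf{3} (1957), 429--440.
\bibitem{DL} L. Dumaz and C. Labb\'e, \emph{Anderson localization for the 1-d Schr\"odinger operator with white noise potential}, J. Funct. Anal. \textbf{286} (2024), 110191.
\bibitem{EGNT} J. Eckhardt, F. Gesztesy, R. Nichols, and G. Teschl, \emph{Inverse spectral theory for Sturm--Liouville operators with distributional potentials}, J. Lond. Math. Soc. \textbf{88} (2013), 801--828.
\bibitem{EMT} I. Egorova, J. Michor, and G. Teschl, \emph{Soliton asymptotics for KdV shock waves via classical inverse scattering}, arXiv:2109.08423.
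\bibitem{El} G. A. El, \emph{The thermodynamic limit of the Whitham equations}, Phys. Lett. A \textbf{311} (2003), 374--383.
\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, New York, 1986.
\bibitem{GT} F. Gesztesy and G. Teschl, \emph{On the double commutation method}, Proc. Amer. Math. Soc. \textbf{124} (1996), 1831--1840.
\bibitem{Gl} E. Glasner, \emph{Ergodic Theory via Joinings}, Amer. Math. Soc., Providence, 2003.
\bibitem{Hal} B. I. Halperin, \emph{Green's functions for a particle in a one-dimensional random potential}, Phys. Rev. \textbf{139} (1965), A104--A117.
\bibitem{KT} T. Kappeler and P. Topalov, \emph{Global wellposedness of KdV in $H^{-1}(\mathbb T,\R)$}, Duke Math. J. \textbf{135} (2006), 327--360.
\bibitem{KMV} R. Killip, J. Murphy, and M. Visan, \emph{Invariance of white noise for KdV on the line}, Invent. Math. \textbf{222} (2020), 203--282.
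\bibitem{KV} R. Killip and M. Visan, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. \textbf{190} (2019), 249--305.
\bibitem{Kot} S. Kotani, \emph{Korteweg--de Vries Flows with General Initial Conditions}, Springer, 2024.
\bibitem{QV} J. Quastel and B. Valk\'o, \emph{KdV preserves white noise}, Comm. Math. Phys. \textbf{277} (2008), 707--714.
\bibitem{Rem} C. Remling, \emph{Toda maps, cocycles, and canonical systems}, arXiv:1712.00503.
\bibitem{Sin} Ya. G. Sinai, \emph{Ergodic properties of a gas of one-dimensional hard rods with an infinite number of degrees of freedom}, Funct. Anal. Appl. \textbf{6} (1972), 35--43.
\end{thebibliography}

\end{document}
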